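\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\Surv}{\mathrm{Surv}}

\title{Survival and the Brunet--Derrida correction for\\ branching random walk with non-local competition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Bolker--Pacala--Dieckmann--Law (BPDL) model on $\Z^d$ with large carrying capacity $N$. Maillard and Penington proved global survival and a shape theorem for jumps of finite range and competition kernels with fast exponential decay. We remove both restrictions: the jumps need no moments, and the competition profile need only be summable. On-site competition is assumed for the shape theorem, and an example shows that it cannot be dropped. We then determine the error in the shape theorem. If the profile has mass $o(r^{-2})$ outside the ball of radius $r$, the front is slowed down by order $(\log N)^{-2}$, with the constant predicted by Brunet and Derrida, in every dimension. This tail condition is optimal. For power-law tails of mass $r^{-\alpha}$ with $\alpha<2$, the slowdown has order $(\log N)^{-\alpha}$.
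\end{abstract}

\noindent\textbf{MSC2020 subject classifications:} 60K35; 60J80; 92D25.

\section{Introduction}

\subsection{Definition of the model}

Fix $\gamma>0$ and a probability measure $p$ on $\Z^d$ whose support spans $\R^d$. Let $\Lambda:\Z^d\to[0,\infty)$ have total mass $1/N\in(0,\infty)$. The BPDL model, or \emph{branching random walk with non-local competition}, is the Markov chain $(\xi_t)_{t\ge0}$ on finite particle configurations in which each particle at a site $x$
\begin{itemize}
\item gives birth to a particle at $x$ at rate $1$;
\item moves to $x+z$ at rate $\gamma p(z)$;
\item dies at rate $K_t(x)=\sum_z\Lambda(z)\xi_t(x-z)$.
\end{itemize}
We write $\P_\xi$ for its law when $\xi_0=\xi$, $S_t=\{x:\xi_t(x)>0\}$ for the occupied set, and $\Surv$ for the event that $S_t\ne\emptyset$ for all $t$.

Fix $\lambda\in(0,1]$ and a function $\varrho:[0,\infty)\to(0,1]$ that decreases to $0$, however slowly. We call $\Lambda$ \emph{admissible} if
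\begin{equation}\label{eq:adm}
N\Lambda(0)\ge\lambda\qquad\text{and}\qquad N\sum_{\|z\|>r}\Lambda(z)\le\varrho(r)\quad\text{for all }r\ge0.
\end{equation}
The main example is $\Lambda=\Lambda_1/N$, where the \emph{profile} $\Lambda_1$ is any probability measure with $\Lambda_1(0)>0$. Unless stated otherwise, $\Lambda$ is admissible and $\xi_0$ is any finite non-empty configuration. The phrase `for large $N$' means for $N\ge N_0$, where $N_0$ may depend on $\gamma,p,\lambda,\varrho$ and on other fixed parameters, but not on $\Lambda$ or $\xi_0$.

\subsection{Main results}

Our first result gives the asymptotics of the extinction probability.

\begin{theorem}[Global survival]\label{th:surv}
As $N\to\infty$, uniformly over admissible kernels,
\[
\sup_{\xi\ne0}\P_\xi(\Surv^c)=\P_{\delta_0}(\Surv^c)=\Lambda(0)+O(N^{-4/3}).
\]
\end{theorem}

If $\Lambda(0)=0$, a lone particle cannot die, and survival is certain. Thus for \emph{every} profile $\Lambda_1$, the process with kernel $\Lambda_1/N$ survives with probability $1-O(1/N)$.

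To describe the spread of the population, put
\[
\psi(\theta)=1+\gamma\sum_zp(z)(e^{\theta\cdot z}-1),\qquad I(v)=1+\sup_{\theta\in\R^d}\big(\theta\cdot v-\psi(\theta)\big),\qquad \cI_1=\{v:I(v)\le1\}.
\]
Here $I$ is the rate function of the underlying random walk, and $\cI_1$ is the limit shape without competition \cite{Big}. It may be unbounded. Let $\Omega$ be the interior of $\{\psi<\infty\}$, and let $d_H$ denote the Hausdorff distance.

\begin{theorem}[Shape theorem]\label{th:shape}
Let $\delta>0$. For large $N$, almost surely on $\Surv$, the following holds for all large $t$: inside the ball of radius $1/\delta$, every point of either of the sets $S_t/t$ and $\cI_1$ is within distance $\delta$ of the other set. If $0\in\Omega$, then for large $N$,
\[
\limsup_{t\to\infty}d_H(S_t/t,\cI_1)\le\delta\qquad\text{almost surely on }\Surv.
\]
\end{theorem}

The next two theorems quantify the error. For $\theta\in\Omega$ let
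\[
\sigma^2(\theta)=\gamma\sum_zp(z)(\theta\cdot z)^2e^{\theta\cdot z},\qquad H_t(\theta)=\max_{x\in S_t}\theta\cdot x.
\]
We call $\theta\in\Omega$ \emph{critical} if $\theta\cdot\nabla\psi(\theta)=\psi(\theta)$. Then $\theta$ is an outer normal to $\cI_1$ at $\nabla\psi(\theta)$, and without competition $H_t(\theta)$ has speed $\psi(\theta)$. If $\Omega=\R^d$, every direction $e$ with $p(\{z:e\cdot z>0\})>0$ contains exactly one critical vector.

\begin{theorem}[Brunet--Derrida correction]\label{th:BD}
Suppose that $\varrho(r)=o(r^{-2})$, and let $\ep>0$.
\begin{enumerate}
\item[(a)] Let $\theta$ be critical. For large $N$, almost surely on $\Surv$,
\[
\limsup_{t\to\infty}\left|\frac{H_t(\theta)}t-\psi(\theta)+\frac{\pi^2\sigma^2(\theta)}{2(\log N)^2}\right|\le\frac{\ep}{(\log N)^2}.
\]
\item[(b)] Suppose that $\Omega=\R^d$ and that $0$ is interior to the convex hull of the support of $p$. For large $N$, almost surely on $\Surv$,
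\[
\limsup_{t\to\infty}d_H\big(S_t/t,\cI_1^{(N)}\big)\le\frac{\ep}{(\log N)^2},\quad\text{where }\ 
\cI_1^{(N)}=\left\{v:I(v)+\frac{\pi^2\sigma^2(\nabla I(v))}{2(\log N)^2}\le1\right\}.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Slowly decaying competition]\label{th:slow}
Let $\theta$ be critical and $\alpha\in(0,2]$. Let $\Lambda=\Lambda_1/N$, where $\Lambda_1(x)(1+\|x\|)^{d+\alpha}$ is bounded away from $0$ and $\infty$. There are $c,C>0$ such that for large $N$, almost surely on $\Surv$,
\[
\psi(\theta)-\frac C{(\log N)^\alpha}\le\liminf_{t\to\infty}\frac{H_t(\theta)}t\le\limsup_{t\to\infty}\frac{H_t(\theta)}t\le\psi(\theta)-\frac c{(\log N)^\alpha}.
\]
For $\alpha=2$, the profile can be chosen to make $c$ arbitrarily large. In particular, Theorem~\ref{th:BD} is false with $O(r^{-2})$ in place of $o(r^{-2})$.
\end{theorem}

Finally, the shape theorem needs the first condition in \eqref{eq:adm}.

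\begin{prop}\label{prop:ex}
Let $d=1$, $p=\delta_1$, $\gamma\in(0,1)$, and $\Lambda(x)=1/(Nx(x+1))$ for $x\ge1$, with $\Lambda(x)=0$ otherwise. For every $N$, the process survives and $d_H(S_t/t,\{0\})\to0$ almost surely, although $\gamma\in\cI_1$.
\end{prop}

\subsection{Discussion and comparison with the literature}

\paragraph{Previous works on the BPDL model.}
The model comes from ecology \cite{BP,LD}. Survival was proved for variants of it by Etheridge \cite{Eth} and by Birkner and Depperschmidt \cite{BiDe}, under conditions that compare the competition kernel with the jump kernel or with its on-site part.

The closest earlier work is that of Maillard and Penington \cite{MP}. They assume that $p$ has finite range, that $N\Lambda(0)\ge\lambda$, and that $N\Lambda(x)\le e^{-\kappa\|x\|}$ outside a fixed ball, with $\kappa$ sufficiently large. For large $N$ they obtain survival, and a $\delta$-approximation of the shape by $\cI_1$, each with probability $1-\delta$. In their shape theorem $\kappa$ depends on $\delta$, and no rate in $N$ is given. They point out that their method does not reach jumps of infinite range. Their kernels are admissible, so Theorems~\ref{th:surv} and~\ref{th:shape} contain their two theorems.

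We take three ideas from \cite{MP}. On-site competition bounds the density whatever the initial state. A local population dense enough to cause killing is also large enough to carry the front forward. And a contour argument needs only joint bounds on bad events, not independence.

\paragraph{Finite-size corrections to front speeds.}
Brunet and Derrida \cite{BD} predicted the $(\log N)^{-2}$ slowdown. It was proved by B\'erard and Gou\'er\'e \cite{BG} for branching random walk with selection of the $N$ rightmost particles, and by Mueller, Mytnik and Quastel \cite{MMQ} for the Fisher--KPP equation with noise. Both models are one-dimensional and have a comparison principle. To our knowledge, Theorem~\ref{th:BD} is the first such result for the BPDL model. Our test functions are modifications of the product of an exponential and a sine that appears in \cite{BD} and, for example, in \cite{BBS}.

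\paragraph{The non-local Fisher--KPP equation.}
For the deterministic equation on $\R$, Penington \cite{Pen} and Bouin, Henderson and Ryzhik \cite{BHR} found that the delay of the front changes from logarithmic to polynomial in time when the kernel decays more slowly than $|x|^{-3}$. This is our threshold $\alpha=2$. As in their work, the upper bound in Theorem~\ref{th:slow} uses a lower bound on the density behind the front. There the asymptotic speed is unchanged, whereas here the tail determines its dependence on $N$.

\paragraph{What remains open.}
We do not prove that $H_t(\theta)/t$ converges for fixed $N$. Birkner, Callegaro and \v{C}ern\'y \cite{BCC} recently proved the existence of a speed for a class of non-monotone systems on $\Z$ with discrete time and finite range, and they note that the question is open for the present model. We also do not know whether the threshold $N_0$ for survival can be chosen independently of the profile.

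\subsection{Proof outline}

\paragraph{Lower bounds.}
We follow a weighted particle count $W_t=\sum_x\xi_t(x)w(x-vt)$, where $w$ is a subsolution of the linearised dynamics. We only need to control $W_t$ while it is below a ceiling $A$. In that case the density is much smaller than $N$ wherever $w$ is not tiny, so competition is negligible there. Where $w$ is tiny, we make it so steep that the jumps compensate for any bounded killing rate. Hence $W_t$ drifts upwards. The logarithm of $w$ may vary by about $\log N$ over the first region, and this constraint produces the Brunet--Derrida constant.

The killing rate is bounded at many space-time points at once by a single exponential supermartingale. This replaces the multi-scale estimates of \cite{MP}, and it is the reason that no tail assumptions are needed.

\paragraph{Upper bounds.}
The descendants of one particle have mean density $O(N)$. They are therefore unlikely to cross a moving slab of width slightly more than $\log N$, and a renewal inequality bounds the speed. For slowly decaying kernels, we show instead that the descendants of a particle either stay sparse, which slows them down, or fill a ball of radius of order $\log N$, whose inhabitants kill at a distance.

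\subsection{Overview of the article}
Section~\ref{sec:fam} collects first-moment estimates. Section~\ref{sec:main} derives the main results from three propositions. These are proved in Section~\ref{sec:lower} (lower bounds) and Section~\ref{sec:upper} (upper bounds). Three lemmas are deferred to Section~\ref{sec:lemmas}.

\subsection{Notation}
We put $\ell=\log N$ and $M=N/\lambda$, so that $K_t(x)\ge\xi_t(x)/M$. We write $|\xi|$ for the number of particles, $\|\cdot\|$ for the Euclidean norm and $(\cF_t)$ for the filtration of the process. Constants $c,C$ may change from line to line and do not depend on $N$. The \emph{drift} of a process is the density of the predictable part of its semimartingale decomposition.

\section{Families of descendants}\label{sec:fam}

The \emph{family} of a particle consists of itself and its later descendants. Let $\chi_t$ be the configuration of the family of a particle that is at the origin at time $0$. The estimates below do not depend on the other particles present.

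A family is obtained by deleting particles from a branching random walk without competition, whose size is a Yule process (see \cite[Section 2]{MP}). Hence $\E|\chi_t|^2\le2e^{2t}$. If $\psi(\theta)<\infty$, let $X$ be, under $\P^\theta$, the walk started at $0$ that jumps by $z$ at rate $\gamma p(z)e^{\theta\cdot z}$. For every path functional $G\ge0$, the many-to-one formula gives
\begin{equation}\label{eq:mto}
\E\sum_u e^{\theta\cdot X_t(u)-\psi(\theta)t}\,G\big((X_s(u))_{s\le t}\big)\le\E^\theta G\big((X_s)_{s\le t}\big).
\end{equation}
The sum runs over the members of the family at time $t$, and $X(u)$ is the ancestral path of $u$. For $\theta\in\Omega$, under $\P^\theta$, the variable $X_1$ has mean $\nabla\psi(\theta)$ and a finite exponential moment, and $\theta\cdot X_1$ has variance $\sigma^2(\theta)$. We also have
\begin{equation}\label{eq:dual}
1-I(\nabla\psi(\theta))=\psi(\theta)-\theta\cdot\nabla\psi(\theta).
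\end{equation}

\begin{lemma}\label{lem:mean}
If $N\ge1$, then $\E\chi_t(x)\le M$ for all $t$ and $x$.
\end{lemma}

\begin{proof}
Since $K_t(x)\ge\chi_t(x)/M$, Jensen's inequality shows that $u_t(x)=\E\chi_t(x)$ satisfies
\[
\partial_tu_t(x)\le u_t(x)-u_t(x)^2/M+\gamma\sum_zp(z)\big(u_t(x-z)-u_t(x)\big).
\]
Where $u_t(x)>M$, the right side is at most $\gamma\sup_y(u_t(y)-M)_+$. As $u_0\le M$, Gronwall's lemma concludes the proof.
\end{proof}

\begin{lemma}\label{lem:speed}
Let $\Lambda$ be arbitrary, $\psi(\theta)<\infty$, $s>0$ and $a\in\R$. If $e^{-ans}\,\E\sum_x\xi_{ns}(x)e^{\theta\cdot x}$ is bounded in $n\in\N$, then $\limsup_tH_t(\theta)/t\le a$ almost surely. The hypothesis always holds with $a=\psi(\theta)$.
\end{lemma}

\begin{proof}
The process $\sum_x\xi_t(x)e^{\theta\cdot x-\psi(\theta)t}$ is a non-negative supermartingale. By the maximal inequality, the probability that $H_t(\theta)>(a+\ep)ns$ for some $t\in[ns,(n+1)s]$ is $O(e^{-\ep ns})$. Apply the Borel--Cantelli lemma.
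\end{proof}

\section{Proof of the main results}\label{sec:main}

Let $\Psi_v(\theta)=\psi(\theta)-\theta\cdot v$. Then $\inf\Psi_v=1-I(v)$ and $\cI_1=\{v:\Psi_v\ge0\}$. Define
\[
\cV=\Big\{v:\inf_\theta\Psi_v(\theta)/(1+\|\theta\|)>0\Big\}\subset\cI_1.
\]

\begin{lemma}\label{lem:V}
The set $\cV$ is non-empty and dense in $\cI_1$.
\end{lemma}

\begin{proof}
Take $r$ so large that $\gamma\sum_{\|z\|>r}p(z)\le\frac12$ and the part of the support of $p$ within distance $r$ of $0$ spans $\R^d$. For $v_0=\gamma\sum_{\|z\|\le r}zp(z)$,
\[
\Psi_{v_0}(\theta)\ge\tfrac12+\gamma\sum_{\|z\|\le r}p(z)(e^{\theta\cdot z}-1-\theta\cdot z).
\]
Since $e^s-1-s\ge(|s|-1)_+$, we get $v_0\in\cV$. As $\Psi_v$ is affine in $v$, we have $(1-s)v+sv_0\in\cV$ for all $v\in\cI_1$ and $s\in(0,1]$.
\end{proof}

The lower bounds are expressed through the event that the population reaches the velocity $v$:
\[
\cR(v)=\Surv\cap\Big\{\limsup_{t\to\infty}\operatorname{dist}(v,S_t/t)\le\ell^{-4}\Big\}.
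\]

\begin{prop}\label{prop:lower}
\begin{enumerate}
\item[(a)] Let $v\in\cV$. For large $N$, $\cR(v)$ holds almost surely on $\Surv$. Moreover, $\P_\xi(\Surv^c)\le N^{-2}$ whenever $N^{1/3}\le\max_x\xi(x)\le N$.
\item[(b)] Let $\Theta\subset\Omega$ be compact and $\ep>0$. There are $c,C>0$ such that the following holds for large $N$. If $\theta\in\Theta$ and $v=\nabla\psi(\theta)$ satisfy
\begin{equation}\label{eq:room}
1-I(v)\ge\frac{\pi^2\sigma^2(\theta)+\ep}{2\ell^2}+C\varrho(c\ell),
\end{equation}
then $\cR(v)$ holds almost surely on $\Surv$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:upper}
Let $\Theta\subset\Omega$ be compact and $\ep,C_1>0$. For large $N$ and every $\theta\in\Theta$ with $|1-I(\nabla\psi(\theta))|\le C_1\ell^{-2}$, almost surely
\[
\limsup_{t\to\infty}\frac{H_t(\theta)}t\le\psi(\theta)-\frac{\pi^2\sigma^2(\theta)-\ep}{2\ell^2}.
\]
\end{prop}

\begin{prop}\label{prop:slow}
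Let $\theta$ be critical and $\alpha,\kappa,r_0>0$. Suppose that $N\Lambda(x)\ge\kappa(r_0+\|x\|)^{-d-\alpha}$ for all $x$. For large $N$, almost surely
\[
\limsup_{t\to\infty}H_t(\theta)/t\le\psi(\theta)-c\kappa\ell^{-\alpha},
\]
where $c=c(\gamma,p,\lambda,\varrho,\theta,\alpha)>0$. There is $c_0=c_0(\gamma,p,\lambda)>0$ such that the same $c$ works for all $\varrho$ with $\varrho(0)\le c_0$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{th:surv}]
To die out, the process must visit a state with one particle, so the supremum is attained at $\delta_0$. From $\delta_0$, the first birth or death is a death with probability $\Lambda(0)/(1+\Lambda(0))$. This gives the lower bound.

Let $\tau$ be the first time that some site carries $\lceil N^{1/3}\rceil$ particles, and let $q=\lceil N^{1/3}\rceil/N$. Before $\tau$ all killing rates are at most $q$, so $q^{|\xi_{t\wedge\tau}|}$ is a supermartingale. Starting from two particles, extinction before $\tau$ therefore has probability at most $q^2$. By Proposition~\ref{prop:lower}(a), extinction after $\tau$ has probability at most $N^{-2}$. Thus $\P_{\delta_0}(\Surv^c)\le\Lambda(0)+q^2+N^{-2}$.
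\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:shape}]
By Lemma~\ref{lem:V}, there is a finite subset of $\cV$ that comes within $\delta/2$ of every point of $\cI_1$ of norm at most $1/\delta$. Applying Proposition~\ref{prop:lower}(a) to its elements gives one inclusion.

The set $\cI_1$ is an intersection of half-spaces $\{v:\theta\cdot v\le\psi(\theta)\}$, and countably many suffice by Lindel\"of's theorem. By Lemma~\ref{lem:speed}, almost surely every limit point of $S_t/t$ as $t\to\infty$ lies in $\cI_1$. The other inclusion follows by compactness. If $0\in\Omega$, then Lemma~\ref{lem:speed} also shows that $\cI_1$ and, for large $t$, $S_t/t$ lie in a fixed ball. This gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:BD}(a) and~\ref{th:slow}]
Write $\sigma^2=\sigma^2(\theta)>0$, and let $v_s=\nabla\psi((1-s)\theta)$ for small $s\ge0$. By \eqref{eq:dual} and criticality,
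\[
1-I(v_s)=s\sigma^2+O(s^2),\qquad\theta\cdot v_s=\psi(\theta)-s\sigma^2+O(s^2).
\]
Take $c,C$ from Proposition~\ref{prop:lower}(b), with $\Theta$ a compact neighbourhood of $\theta$. Define $s$ by
\[
s\sigma^2=(\pi^2\sigma^2+2\ep)/(2\ell^2)+2C\varrho(c\ell).
\]
Then $s\to0$ as $N\to\infty$, and $(1-s)\theta$ satisfies \eqref{eq:room} for large $N$. So, almost surely on $\Surv$,
\[
\liminf_{t\to\infty}\frac{H_t(\theta)}t\ge\theta\cdot v_s-\|\theta\|\ell^{-4}\ge\psi(\theta)-\frac{\pi^2\sigma^2+3\ep}{2\ell^2}-3C\varrho(c\ell).
\]
This proves both lower bounds, because in Theorem~\ref{th:slow} we may take $\varrho(r)=O(r^{-\alpha})$. The upper bounds are Propositions~\ref{prop:upper} and~\ref{prop:slow}.

For the last claim of Theorem~\ref{th:slow}, take $\Lambda_1(x)$ proportional to $\delta_0(x)+\ep_0r_0^2(r_0+\|x\|)^{-d-2}$, with $r_0\ge1$. The second term has total mass at most $C\ep_0$, uniformly in $r_0$. For a small fixed $\ep_0$, we may therefore take $\lambda=\frac12$, $\varrho(0)\le c_0$ and $\kappa=\ep_0r_0^2/2$ in Proposition~\ref{prop:slow}. Now choose $r_0$ large.
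\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:BD}(b)]
Here $\psi$ is smooth and superlinear, with positive definite Hessian. So $\nabla\psi$ is a diffeomorphism of $\R^d$ with inverse $\nabla I$, and $\Theta=\nabla I(\cI_1)$ is compact. Let
\[
\mathcal J_a=\Big\{v\in\cI_1:I(v)+\frac{\pi^2\sigma^2(\nabla I(v))+a}{2\ell^2}\le1\Big\},
\]
so that $\mathcal J_0=\cI_1^{(N)}$. Apply Proposition~\ref{prop:lower}(b) to a finite $\ell^{-4}$-net of $\mathcal J_{2\ep}$. Almost surely on $\Surv$, for large $t$, all of $\mathcal J_{2\ep}$ is within $3\ell^{-4}$ of $S_t/t$.

Next, let $C_1=\frac{\pi^2}2\max_\Theta\sigma^2$, and let $\Theta'$ be the set of $\theta\in\Theta$ to which Proposition~\ref{prop:upper} applies. Use that proposition on a countable dense subset of $\Theta'$. Almost surely, every limit point $v$ of $S_t/t$ lies in $\cI_1$ and satisfies
\[
\theta\cdot v\le\psi(\theta)-(\pi^2\sigma^2(\theta)-\ep)/(2\ell^2)\qquad\text{for all }\theta\in\Theta'.
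\]
If $\nabla I(v)\in\Theta'$, taking $\theta=\nabla I(v)$ in this and in \eqref{eq:dual} gives $v\in\mathcal J_{-\ep}$. Otherwise $v\in\mathcal J_0\subset\mathcal J_{-\ep}$, by the choice of $C_1$.

It remains to check that $d_H(\mathcal J_{2\ep},\mathcal J_{-\ep})\le C\ep\ell^{-2}$. A point $v\in\mathcal J_{-\ep}\setminus\mathcal J_{2\ep}$ has $I(v)\ge\frac12$ for large $N$. Move it a fraction $4\ep\ell^{-2}$ of the way to $\nabla\psi(0)$, where $I$ vanishes. By convexity, $I$ drops by at least $2\ep\ell^{-2}$, while $\sigma^2\circ\nabla I$ changes by $O(\ell^{-2})$. The new point therefore lies in $\mathcal J_{2\ep}$. As $\ep$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ex}]
The leftmost occupied site suffers no killing and receives no immigrants. Its population is a linear birth-and-death chain with rates $1$ and $\gamma$, which survives with probability at least $1-\gamma$. If the site empties, its last particle moves to the right, and we start again. So almost surely some site $x_0$ is eventually leftmost forever, and $e^{-(1-\gamma)t}\xi_t(x_0)$ has a positive finite limit. By Lemma~\ref{lem:speed}, $\max S_t=O(t)$. Hence $K_t\to\infty$ uniformly on $S_t\setminus\{x_0\}$.

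For $\theta>0$, the non-negative process $V_t=e^{-t}\sum_x\xi_t(x)e^{\theta x}$ has drift
\[
b_t=e^{-t}\sum_x\xi_t(x)e^{\theta x}\big(\psi(\theta)-1-K_t(x)\big).
\]
For large $t$ only $x_0$ contributes a positive term, so $\int_0^\infty(b_t)_+\,dt<\infty$ almost surely. The process $n+V_t-\int_0^t(b_s)_+\,ds$, stopped when the integral reaches $n$, is a non-negative local supermartingale. It follows that $V$ is almost surely bounded. Thus $\limsup_t\max S_t/t\le1/\theta$, and $\theta$ is arbitrary.
\end{proof}

\section{Proof of Proposition~\ref{prop:lower} (contour argument)}\label{sec:lower}

\subsection{Cells, weights and tubes}

The three lemmas in this subsection are proved in Section~\ref{sec:lemmas}. Given $R\ge0$, let
\[
K^R_t(x)=\sum_{\|z\|>R}\Lambda(z)\xi_t(x-z).
\]
A \emph{cell} is a pair $(x,k)\in\Z^d\times\N_0$. It is \emph{crowded} if, for some $t\in[k,k+1]$, either $K_t(x)>K_*$ or $K_t^R(x)>K_*\varrho(R)$. The constant $K_*$ is provided by the next lemma.

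\begin{lemma}[Joint bound on killing rates]\label{lem:crowd}
There is $K_*=K_*(\gamma,\lambda)\ge1$ such that, for every $R$ and every $\xi_0$, any $n$ distinct cells with $k\ge1$ are all crowded with probability at most $e^{-nN}$. If $\xi_0\le N$ everywhere, cells with $k=0$ are allowed too.
\end{lemma}

Define the linearised operator in the frame of velocity $v$ by
\[
\cL_vw(y)=w(y)-v\cdot\nabla w(y)+\gamma\sum_zp(z)\big(w(y+z)-w(y)\big).
\]
Let $B\ge\max(1,\|v\|)$ be a constant. The parameters $A\ge1$, $\eta\in[\ell^{-3},\frac12]$ and $R\ge0$ may depend on $N$. A $C^1$ function $w:\R^d\to(0,1]$ is a \emph{weight} for $v$, with these parameters, if:
\begin{enumerate}
\item[(W1)] $w(0)=1$, $\|\nabla\log w\|\le B$, and $w(y)\le N^Be^{-\|y\|}$ for all $y$;
\item[(W2)] at each $y$, either $\cL_vw(y)\ge(K_*+2)w(y)$, or else
\[
\cL_vw(y)\ge(K_*\varrho(R)+3\eta)w(y)\quad\text{and}\quad w(y)\ge\frac{2Ae^{BR}}{\eta N}.
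\]
\end{enumerate}

\begin{lemma}[Existence of weights]\label{lem:weight}
\begin{enumerate}
\item[(a)] Let $v\in\cV$. There are constants $B,\eta$ and a function $w(y)\le Ce^{-\|y\|}$, none depending on $N$ or $\varrho$, with the following property. If $R$ is fixed with $K_*\varrho(R)\le\eta$, there is $c(R)>0$ such that, for large $N$, $w$ is a weight for $v$ whenever $A\le c(R)N$.
\item[(b)] Let $\Theta\subset\Omega$ be compact and $\ep>0$. There are $c,C,B>0$ and $\delta\in(0,\frac12)$ such that, for large $N$, each $v=\nabla\psi(\theta)$ with $\theta\in\Theta$ satisfying \eqref{eq:room} has a weight with $A=N^{\delta/3}$, $\eta=\ell^{-3}$ and $R=c\ell$.
\end{enumerate}
\end{lemma}

Fix a weight $w$ for $v$, and define crowded cells using its parameter $R$. The function $\bar w=(w-N^{-2})_+$ vanishes outside the ball of radius $(B+2)\ell$. A \emph{tube} is specified by a starting point $a\in\R^d$, a starting time $s\in\N_0$ and an integer duration $T\le\ell^5$. Its \emph{mass} is
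\[
W_t=\sum_x\xi_t(x)\bar w\big(x-a-v(t-s)\big),\qquad t\in[s,s+T].
\]
The cells of the tube are the $(x,k)$ with $\|x-a\|\le\ell^6$ and $s\le k<s+T$. For large $N$ they cover the support of the summand, and there are at most $D:=\ell^{6d+6}$ of them. The tube is \emph{clear} if none of its cells is crowded.

If $K_t(x)\le K_*$, then $\xi_t(x)\le K_*M$. So, for large $N$,
\begin{equation}\label{eq:small}
N^{-2}\sum_{\|x-a\|\le\ell^6}\xi_t(x)\le1\qquad\text{whenever $K_t\le K_*$ at all these sites.}
\end{equation}
By (W1), $\bar w(y-z)\ge e^{-B\|z\|}\bar w(y)-N^{-2}\one_{\{\bar w(y)>0\}}$. Hence a clear tube satisfies
\begin{equation}\label{eq:shift}
\sum_x\xi_t(x)\bar w\big(x-z-a-v(t-s)\big)\ge e^{-B\|z\|}W_t-1\qquad\text{for all }z\in\R^d.
\end{equation}
Given $J\in[4,A]$, we say that the tube \emph{fails} if it is clear, $W_s\ge J$, and
\[
W_t<\tfrac12\min\big(A,Je^{\eta(t-s)}\big)\quad\text{for some }t\in[s,s+T].
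\]

\begin{lemma}[Joint bound on failures]\label{lem:tube}
Consider $n$ tubes that start at or after time $s_0$, such that no cell belongs to more than $D$ of them. For large $N$, the conditional probability given $\cF_{s_0}$ that they all fail is at most $(2e^{-J/D^2})^n$.
\end{lemma}

\subsection{Percolation of tubes}

\begin{lemma}\label{lem:perc}
Fix $\beta\in(0,\frac13]$ and $B$, and suppose that $v$ has a weight with $A=N^\beta$. Let $s=1$, or let $s=0$ and $\xi_0\le N$. Let $E\in\cF_s$ be an event with $\P(E)\ge e^{-N/2}$ on which $\xi_s(0)\ge N^{1/3}$. Then $\P(\cR(v)\mid E)\ge1-N^{-2}$ for large $N$.
\end{lemma}

\begin{proof}
Take $J=A^{1/2}$ and $T=\lceil\ell^4\rceil$, so that $Je^{\eta T}\ge A$, and let $e_1$ be a unit vector. To $(i,j)\in\N_0^2$ attach the tube of duration $T$ that starts at time $s+(i+j)T$ from the point $(i+j)Tv+je_1$. No cell belongs to more than $D$ of these tubes. Call $(i,j)$ \emph{open} if its tube is clear and does not fail, and \emph{closed} otherwise.

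On $E$, the tube $(0,0)$ has initial mass at least $J$. If an open tube $(i,j)$ has initial mass at least $J$, then its mass stays positive and ends at $A/2$ or more. By \eqref{eq:shift}, the tubes $(i+1,j)$ and $(i,j+1)$ then have initial mass at least $e^{-B}A/2-1\ge J$. An infinite oriented open path from $(0,0)$ therefore gives, at every time $t\ge s$, a particle within $C\ell+t/T$ of $vt$. This implies $\cR(v)$.

We next bound the probability of many closed sites. Conditionally on $E$, any $k\ge1$ distinct cells of these tubes are all crowded with probability at most $e^{-kN+N/2}\le e^{-kN/2}$. If $m$ given tubes are all unclear, choose a crowded cell in each. There are at most $D^m$ choices, and each yields at least $m/D$ distinct cells. So this event has conditional probability at most $(De^{-N/(2D)})^m$. Among $n$ closed sites, at least half are unclear or at least half fail. With Lemma~\ref{lem:tube}, we conclude that for large $N$, any $n\ge1$ given sites are all closed with conditional probability at most
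\[
2^{n+1}\max\big(De^{-N/(2D)},\,2e^{-J/D^2}\big)^{n/2}\le N^{-3n}.
\]

We finish with the standard contour argument (see \cite[Section 10]{Dur}, or the proof of \cite[Theorem 1.1]{MP}). Call an oriented bond closed if its starting site is closed. If there is no infinite open path from the origin, some dual cycle through a fixed dual edge, of length $m\ge4$, crosses $m/2$ specified closed bonds. These bonds have at least $m/4$ distinct starting sites, and there are at most $3^{m-1}$ cycles of length $m$. The conditional probability of this is at most $\sum_{m\ge4}3^{m-1}N^{-3m/4}\le N^{-2}$.
\end{proof}

\subsection{Restarting}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
By Lemma~\ref{lem:weight}, Lemma~\ref{lem:perc} applies to $v$ in both (a) and (b). With $s=0$ and a translation, it gives the second claim of (a). It remains to show that $\cR(v)$ holds almost surely on $\Surv$.

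Call a site $x$ \emph{tame} for a configuration $\xi$ if $\P_\xi(\sup_{t\le1}K_t(x)>K_*)\le e^{-N/2}$. Suppose that $x$ is occupied and tame. Until $K_t(x)$ exceeds $K_*$, the population at $x$ dominates a linear birth-and-death chain with rates $1$ and $\gamma+K_*$. Started from one individual, that chain is at least $n$ at time $1$ with probability at least $e^{-Cn}$. Hence
\[
\P_\xi\big(\xi_1(x)\ge N^{1/3}\big)\ge e^{-CN^{1/3}}-e^{-N/2}\ge e^{-N/2}.
\]
The event $\cR(v)$ is invariant under shifts of space and time. So Lemma~\ref{lem:perc} with $s=1$ gives
\begin{equation}\label{eq:restart}
\P_\xi(\cR(v))\ge\tfrac12e^{-N/2}\qquad\text{whenever $\xi$ has a tame occupied site.}
\end{equation}

Let $E_k$ be the event that $\xi_k$ has no tame occupied site. By Lemma~\ref{lem:crowd} for the cell $(x,1)$ and Markov's inequality, a given site $x$ fails to be tame for $\xi_1$ with probability at most $e^{-N/2}$. By \eqref{eq:mto} with $\theta=0$ and the Cauchy--Schwarz inequality, every family satisfies
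\[
\E\big[|\chi_1|\one_{E_1}\big]\le e\,\P^0(\|X_1\|>r)+(2r+1)^d\sqrt2\,e\cdot e^{-N/4}\le\tfrac12,
\]
if we take first $r$ and then $N$ large. Summing over families gives $\E[|\xi_{k+1}|\one_{E_{k+1}}\mid\cF_k]\le\frac12|\xi_k|$. Iterating this bound shows that $\Surv\cap\bigcap_{k>k_0}E_k$ has probability zero for every $k_0$.

Thus, almost surely on $\Surv$, \eqref{eq:restart} applies to $\xi_k$ for infinitely many $k$. By L\'evy's zero--one law, $\P_{\xi_k}(\cR(v))=\P(\cR(v)\mid\cF_k)$ converges to $\one_{\cR(v)}$. The limit must therefore equal $1$ almost surely on $\Surv$.
\end{proof}

\section{Proof of Propositions~\ref{prop:upper} and~\ref{prop:slow} (upper bounds)}\label{sec:upper}

\subsection{Proof of Proposition~\ref{prop:upper} (crossing a slab)}

Write $\psi=\psi(\theta)$ and $\sigma=\sigma(\theta)$. The vectors $\theta$ under consideration stay away from $0$, so $\sigma\ge c$. Fix $\delta\in(0,\frac13)$ and set
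\[
L=(1+3\delta)\ell,\qquad\omega=(1-\delta)\pi/L,\qquad\Delta=(1-\delta)\sigma^2\omega^2/2.
\]
The \emph{height} of a site $x$ at time $n\in\N_0$ is $y=y(x,n)=\theta\cdot x-(\psi-\Delta)n$. Consider the family of a particle at the origin. Let $u_n(x)$ be the expected number of its members at $x$ at time $n$ whose ancestors at times $0,\dots,n-1$ all had height at most $L$. Put $U_n(x)=e^{y}u_n(x)$.

\paragraph{Step 1: a bound on $U_n$.}
By \eqref{eq:mto} and the Markov property,
\begin{equation}\label{eq:rec}
U_{n+1}(x)\le e^\Delta\,\E^\theta\big[(U_n\one_{\{y\le L\}})(x-X_1)\big].
\end{equation}
If $(x,n+1)$ has height $y$, then $(x-X_1,n)$ has height $y-Y$, where $Y=\theta\cdot X_1-\psi+\Delta$. Under $\P^\theta$, the variable $Y$ has mean $O(\ell^{-2})$ by \eqref{eq:dual}, variance $\sigma^2$, and bounded third absolute moment.

Let $G(y)=\max\{\cos(\omega(y-L/2)),\delta/2\}$. On $[0,L]$ we have $G\ge\delta$, and $G$ equals the cosine within distance $\delta/(2\omega)$ of this interval. So, for $y\in[0,L]$, the second-order Taylor polynomial at $y$ approximates $G(y-s)$ with error at most $C\omega^3|s|^3$, for all $s\in\R$. For large $N$ this gives
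\[
e^\Delta\,\E^\theta G(y-Y)=e^\Delta\big[(1-\tfrac12\sigma^2\omega^2)G(y)+O(\ell^{-3})\big]\le G(y),\qquad y\in[0,L].
\]
It follows by induction on $n$ that $U_n(x)\le(2M/\delta)G(y)$ whenever $y\le L$. Indeed, for $y\le0$ this follows from Lemma~\ref{lem:mean}, and for $y\in(0,L]$ from \eqref{eq:rec} and the last display. One more use of \eqref{eq:rec} gives $U_n\le CM$ at all heights. Also $U_n(x)\le e^{\Delta n}\P^\theta(X_n=x)$, by \eqref{eq:mto}. A Chernoff bound now yields
\begin{equation}\label{eq:U}
U_n(x)\le\min\big(CM,\,e^{Cn-c\|x\|}\big).
\end{equation}

\paragraph{Step 2: a renewal inequality.}
Sum \eqref{eq:U} over $x$, treating separately the sites with $c\|x\|\le Cn$. Since $(1-\delta)L\ge(1+\delta)\ell$, we get
\begin{align*}
\sum_{x:\,y>L}u_n(x)e^{\delta y}&\le e^{-(1-\delta)L}\sum_xU_n(x)\le CN^{-\delta}(n+1)^d,\\
\sum_xu_n(x)e^{\delta y}&\le M^{1-\delta}\sum_xU_n(x)^\delta\le CM(n+1)^d.
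\end{align*}
Let $m_n$ be the supremum of $\E\sum_x\chi_n(x)e^{\delta y(x,n)}$ over all finite initial configurations with a tagged particle at the origin. Decompose each ancestral path at the first integer time when its height exceeds $L$. The Markov property and translation invariance give
\[
m_n\le CM(n+1)^d+CN^{-\delta}\sum_{k=1}^{n-1}(k+1)^d\,m_{n-k}.
\]
For large $N$,
\[
CN^{-\delta}\sum_{k\ge1}(k+1)^de^{-k/\ell^3}\le C'N^{-\delta}\ell^{3d+3}\le\tfrac12.
\]
By induction, $m_ne^{-n/\ell^3}$ is bounded in $n$. By convexity $\psi(\delta\theta)<\infty$, so we may sum over the initial particles and apply Lemma~\ref{lem:speed} to $\delta\theta$. This gives
\[
\limsup_{t\to\infty}\frac{H_t(\theta)}t\le\psi-\frac{(1-\delta)^3}{(1+3\delta)^2}\,\frac{\pi^2\sigma^2}{2\ell^2}+\frac1{\delta\ell^3}.
\]
Choosing $\delta$ small completes the proof.\qed

\subsection{Proof of Proposition~\ref{prop:slow} (killing from behind the front)}

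Fix $v\in\cV$ and take the weight of Lemma~\ref{lem:weight}(a), with $A=c(R)N$. The constants below depend on $\varrho$ only through $R$, and we may take $R=0$ if $\varrho(0)\le c_0:=\eta/K_*$. Write $\psi=\psi(\theta)$, and put
\[
J=D^3,\qquad T=\lceil\ell/\eta\rceil,\qquad t_1=\lceil\ell\rceil+2T,\qquad t_2=t_1+\lceil\ell\rceil.
\]
Let $\cB$ be the set of sites of norm at most $C\ell$, with $C$ so large that, under $\P^\theta$, the walk leaves $\cB$ by time $t_2$ with probability at most $1/N$. Consider the family of a particle at the origin. Let $Z_t$ be the sum of $e^{\theta\cdot X_t(u)-\psi t}$ over the members $u$ whose ancestral path stays in $\cB$ up to time $t$. By \eqref{eq:mto},
\begin{equation}\label{eq:Z}
\E\sum_x\chi_{t_2}(x)e^{\theta\cdot x-\psi t_2}\le\E Z_{t_2}+1/N.
\end{equation}

\paragraph{Step 1: the population stays sparse.}
Let $s=\lceil(\log\ell)^3\rceil$ and $k=\lfloor\ell/s\rfloor$. Let $E_1$ be the event that $\xi_{is}(x)<2J$ for all $x\in\cB$ and $1\le i\le k$. By \eqref{eq:mto}, any family satisfies
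\begin{align*}
\E\sum_x\min(\chi_s(x),2J)\,e^{\theta\cdot x-\psi s}
&\le\P^\theta\big(\theta\cdot X_s-\psi s>-s^{2/5}\text{ or }\|X_s\|>s^2\big)\\
&\qquad+2J(2s^2+1)^de^{-s^{2/5}}.
\end{align*}
As $\theta$ is critical, the first term tends to $\frac12$ by the central limit theorem. The second tends to $0$, because $\log J=O(\log\ell)$. So the sum is at most $\frac23$ for large $N$. Apply this at times $0,s,\dots,(k-1)s$ to the family of each particle counted in $Z$. Since $Z$ is a supermartingale, we obtain $\E[Z_{t_2}\one_{E_1}]\le(2/3)^k$.

\paragraph{Step 2: otherwise it fills a ball.}
For each $x\in\cB$ and each integer $n\in[1,\ell]$, consider the following tubes:
\begin{itemize}
\item the tube that starts from $x$ at time $n$ and has duration $T$;
\item for each $z\in\Z^d$ with $\|z\|\le\ell/(2B)$, the tube that starts from $x+Tv+z$ at time $n+T$ and ends at time $t_2$.
\end{itemize}
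Let $E_2$ be the event that one of these tubes is unclear or fails. By Lemmas~\ref{lem:crowd} and~\ref{lem:tube} and a union bound, $\P(E_2)\le e^{-\ell^2}$. Since $Z_{t_2}\le N^C|\chi_{t_2}|$, the Cauchy--Schwarz inequality gives $\E[Z_{t_2}\one_{E_2}]\le1/N$.

Outside $E_1\cup E_2$, some tube of the first kind starts with mass at least $J$, and so ends with mass at least $A/2$. By \eqref{eq:shift}, the associated tubes of the second kind start with mass at least $N^{-1/2}A/2-1\ge J$. They therefore have mass at least $A/2$ throughout $[t_1,t_2]$. Sum over $z$ and use $w(y)\le Ce^{-\|y\|}$. Throughout $[t_1,t_2]$, there are then at least $cN\ell^d$ particles within distance $C\ell$ of the origin. Consequently, for large $N$,
\[
\min_{x\in\cB}K_t(x)\ge c\kappa\ell^{-\alpha}\qquad\text{for all }t\in[t_1,t_2].
\]

\paragraph{Step 3: conclusion.}
The process $Z_t\exp(\int_0^t\min_{\cB}K_r\,dr)$ is a non-negative local supermartingale. Hence $\E[Z_{t_2}\one_{(E_1\cup E_2)^c}]\le\exp(-c\kappa\ell^{1-\alpha})$. For large $N$, the left side of \eqref{eq:Z} is therefore at most
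\[
\exp(-c\kappa\ell^{1-\alpha})+(2/3)^k+2/N\le\exp(-\tfrac12c\kappa\ell^{1-\alpha}).
\]
This holds for every initial configuration, so it can be iterated at the multiples of $t_2$. As $t_2\le C\ell$, Lemma~\ref{lem:speed} finishes the proof.\qed

\section{Remaining proofs of lemmas}\label{sec:lemmas}

\subsection{Proof of Lemma~\ref{lem:crowd}}

Let $f(z)=\frac N2\Lambda(z)\big(1+\one_{\{\|z\|>R\}}/\varrho(R)\big)$, so that $\sum_zf(z)\le1$. Denote the cells by $(x_i,k_i)$. Let $\tau_i$ be the first time in $[k_i,k_i+1]$ at which $(f*\xi_t)(x_i)>K_*N/2$, and put $\tau_i=k_i+1$ if there is no such time. If cell $i$ is crowded, such a time exists. Define
\[
g_i(y)=\sum_{m\ge0}2^{-m-1}\sum_zp^{*m}(z)f(x_i-y-z),\qquad\phi_i(t)=\tfrac18(t-k_i+1)_+^2.
\]
Then
\[
g_i(y)\ge\tfrac12f(x_i-y),\qquad\sum_yg_i(y)\le1,\qquad\sum_zp(z)g_i(y+z)\le2g_i(y).
\]
Moreover, the $g_i$ with a common value of $k_i$ sum to at most $1$ at each point. Consider
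\[
Y_t=\sum_{i=1}^n\phi_i(t\wedge\tau_i)\sum_yg_i(y)\xi_{t\wedge\tau_i}(y).
\]
Call $i$ \emph{active} at time $t$ if $k_i-1<t\le\tau_i$. At most two values of $k_i$ are active at once, and $\phi_i\le\frac12$ while $i$ is active. So $g=\sum_{i\text{ active}}\phi_i(t)g_i$ takes values in $[0,1]$.

On $[0,1]$ we have $e^s-1\le2s$ and $1-e^{-s}\ge s/2$. Using also $K_t(y)\ge\xi_t(y)/M$, we see that the drift of $e^{Y_t}$, divided by $e^{Y_t}$, is at most
\begin{align*}
&\sum_y\xi_t(y)\Big[\partial_tg(y)+2g(y)+2\gamma\sum_zp(z)g(y+z)-\frac{\xi_t(y)}{2M}g(y)\Big]\\
&\qquad\le\sum_{i\text{ active}}\sum_yg_i(y)\Big[\big(\phi_i'+(2+4\gamma)\phi_i\big)\xi_t(y)-\frac{\phi_i}{2M}\xi_t(y)^2\Big]\\
&\qquad\le\sum_{i\text{ active}}\frac M2\,\frac{(\phi_i'+(2+4\gamma)\phi_i)^2}{\phi_i}.
\end{align*}
The last step maximises the quadratic in $\xi_t(y)$. Since $\phi_i$ is quadratic in time, each term of the last sum is at most $M(3+4\gamma)^2/4$.

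Each index is active for time at most $2$. Also $Y_0=0$ if all $k_i\ge1$, and $Y_0\le nN/8$ if $\xi_0\le N$. Therefore $\E e^{Y_\infty}\le e^{C(\gamma)Mn}$. If all the cells are crowded, then $Y_\infty\ge nK_*N/32$. Markov's inequality gives the lemma with $K_*=32(1+C(\gamma)/\lambda)$.\qed

\subsection{Proof of Lemma~\ref{lem:tube}}

Consider first a single tube. Put $\beta(t)=\min(A,Je^{\eta(t-s)})$ and $Z_t=W_t/\beta(t)$. Call a time $t\in(s,s+T]$ \emph{active} if $Z_{t-}\le1$ and if $K_{t-}(x)\le K_*$ and $K^R_{t-}(x)\le K_*\varrho(R)$ whenever $\|x-a\|\le\ell^6$. The set of active times is predictable.

\paragraph{Step 1: the drift.}
Write $y=x-a-v(t-s)$. For almost every $t$, the drift of $W$ is
\[
\sum_x\xi_t(x)\big[\cL_v\bar w(y)-K_t(x)\bar w(y)\big].
\]
We claim that at almost every active time each bracket is at least $\eta\bar w(y)$. If $\bar w(y)=0$, the time derivative of $\bar w(y)$ vanishes for almost every such $t$, so the bracket is non-negative. If $\bar w(y)>0$, the bracket is at least
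\begin{equation}\label{eq:bracket}
\cL_vw(y)-K_t(x)w(y)-N^{-2}.
\end{equation}
In the first case of (W2), this is at least $2w(y)-N^{-2}\ge w(y)$.

In the second case, (W1) shows that $\bar w\ge2A/(\eta N)-N^{-2}\ge A/(\eta N)$ within distance $R$ of $y$. Since $W_t\le A$, each site within distance $R$ of $x$ then carries at most $\eta N$ particles. So $K_t(x)\le\eta+K_*\varrho(R)$, and \eqref{eq:bracket} is at least $2\eta w(y)-N^{-2}\ge\eta w(y)$. This proves the claim. As $\beta'\le\eta\beta$, the drift of $Z$ is non-negative at almost every active time.

\paragraph{Step 2: a martingale below $Z$.}
Regard births and arrivals as \emph{gains} of $Z$, and deaths and departures as \emph{losses}. A jump of a particle thus causes one of each, and every gain or loss has size at most $1/J$. Let $\Gamma_t^+$ and $\Gamma_t^-$ be the compensator densities of the total gain and the total loss. Let $\Gamma^0_t$ be the derivative of $Z$ between transitions. At almost every active time, Step 1, (W1) and \eqref{eq:small} give
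\[
\Gamma_t^+-\Gamma_t^-+\Gamma_t^0\ge0,\qquad\Gamma_t^-+|\Gamma_t^0|\le C_2:=\gamma+K_*+2B^2+1.
\]
The rate $\Gamma^+_t$ may be large because of long jumps, so we multiply each gain at time $t$ by $\min(1,C_2/\Gamma_t^+)$. Let $Y$ be the compensated sum of these reduced gains minus the losses, taken over active times only. Then $Y$ is a martingale, and the sum of its absolute jumps has compensator density at most $2C_2$. Since $\min(\Gamma^+_t,C_2)-\Gamma^-_t+\Gamma^0_t\ge0$, we have
\[
Z_t-Z_r\ge Y_t-Y_r\qquad\text{whenever all times in $(r,t]$ are active.}
\]

Suppose that the tube fails, with $Z_t<\frac12$. Let $r=\sup\{r'\le t:Z_{r'}\ge1\}$. The tube is clear, so all times in $(r,t]$ are active. Also $Z_r\ge1-1/J\ge\frac34$. Hence $Y_t-Y_r\le-\frac14$, and so $\sup|Y|\ge\frac18$.

\paragraph{Step 3: many tubes.}
We use the Bernstein inequality for martingales (\cite{Fre}; see \cite[Appendix B]{SW} for continuous time). If a martingale starts at $0$, has jumps bounded by $b$, and has predictable quadratic variation at most $V$, then it reaches $x>0$ with probability at most $\exp(-x^2/(2V+2bx))$.

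Let $Y^i$ be the martingale of the $i$-th tube, stopped when $|Y^i|$ first reaches $\frac18$. If all the tubes fail, then $\sum_i\pm Y^i$ reaches $n/8$ for one of the $2^n$ choices of signs. A transition involves at most two sites, so it affects at most $2D$ tubes. We may therefore take $b=2D/J$ and $V=b\cdot2C_2n\ell^5$. Each choice of signs then has conditional probability at most $\exp(-cnJ/(D\ell^5))\le e^{-nJ/D^2}$.\qed

\subsection{Proof of Lemma~\ref{lem:weight}}

For $h>0$ define
\[
\Psi_v^h(\theta)=1-\gamma-\theta\cdot v+\gamma\sum_zp(z)e^{\theta\cdot z-h\|z\|^2}.
\]
This function is finite and convex, and it increases to $\Psi_v$ as $h\downarrow0$. For $w=e^{-F}$ we have
\begin{equation}\label{eq:Lw}
\frac{\cL_vw(y)}{w(y)}=1-\gamma+v\cdot\nabla F(y)+\gamma\sum_zp(z)e^{F(y)-F(y+z)}.
\end{equation}
In particular,
\begin{equation}\label{eq:LwPsi}
\cL_vw/w\ge\Psi_v^h(-\nabla F)\qquad\text{if $\nabla F$ is $2h$-Lipschitz.}
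\end{equation}

\paragraph{Part (a).}
Suppose that $\Psi_v(\theta)\ge2c(1+\|\theta\|)$, and choose $r$ with $c(1+r)\ge2$. By compactness, some $h>0$ satisfies $\Psi_v^h(\theta)>c(1+\|\theta\|)$ for all $\|\theta\|\le r$. Since $\Psi_v^h(0)\le1$, convexity gives $\Psi_v^h(\theta)\ge\|\theta\|/r$ for $\|\theta\|\ge r$. So there is $\eta\in(0,\frac12]$ with $\Psi^h_v(\theta)\ge4\eta(1+\|\theta\|)$ for all $\theta$.

Choose $B\ge\max(1,\|v\|)$ with $4\eta B\ge K_*+2$, and let $w=e^{-F}$, where
\[
F(y)=\begin{cases}h\|y\|^2,&\|y\|\le B/(2h),\\ B\|y\|-B^2/(4h),&\|y\|>B/(2h).\end{cases}
\]
Then (W1) holds for large $N$. By \eqref{eq:LwPsi}, the first case of (W2) holds where $\|y\|>B/(2h)$. Elsewhere $\cL_vw\ge4\eta w$ and $w\ge e^{-B^2/(4h)}$. So the second case holds there as soon as $A\le\frac12\eta e^{-BR-B^2/(4h)}N$.

\paragraph{Part (b).}
All the constants below are uniform over $\theta\in\Theta$. Write $\sigma=\sigma(\theta)$ and $\Psi=\Psi_v$, and note that $\nabla\Psi(\theta)=0$ and $\Psi(\theta)=1-I(v)\ge0$. The Hessian $\Sigma=\nabla^2\psi(\theta)$ is positive definite. Choose a basis $u_1,\dots,u_d$ that is orthonormal for $\Sigma$ and satisfies $\theta=\sigma u_1$. Write $y_j=u_j\cdot y$ and $|\zeta|^2=\zeta\cdot\Sigma\zeta$.

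\emph{Choice of constants.} Put
\[
\omega_1=\frac{\pi\sigma+\delta}{(1-\delta)^{3/2}\ell},\qquad\omega_j=\frac\delta\ell\quad(j\ge2),
\]
where $\delta\in(0,\frac12)$ is so small that
\begin{equation}\label{eq:omega}
(1+\delta)\sum_j\omega_j^2\le(\pi^2\sigma^2+\ep/2)/\ell^2.
\end{equation}
Next choose $\zeta_0\in(0,1)$ so small that, for $|\zeta|\le\zeta_0$ and every $j$, we have $\theta-\zeta\in\Omega$ and
\begin{equation}\label{eq:local}
\Psi(\theta-\zeta)\ge\Psi(\theta)+\tfrac12(1-\tfrac\delta2)|\zeta|^2,\qquad
\gamma\sum_zp(z)z_j^2e^{(\theta-\zeta)\cdot z+2\zeta_0|z_j|}\le1+\tfrac\delta2.
\end{equation}
Let $C_3=\sum_j\|u_j\|^2$. Choose $h\in(0,\zeta_0^2]$ so small that $\Psi^{C_3h}_v(\theta-\zeta)\ge\Psi(\theta)+\zeta_0^2/4$ for $|\zeta|=\zeta_0$. This is possible by \eqref{eq:local}, since $\Psi-\Psi_v^{C_3h}=O(h)$ on that sphere. As $\Psi_v^{C_3h}(\theta)\le\Psi(\theta)$, convexity gives
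\begin{equation}\label{eq:far}
\Psi_v^{C_3h}(\theta-\zeta)\ge\Psi(\theta)+\zeta_0|\zeta|/4\qquad\text{for }|\zeta|\ge\zeta_0.
\end{equation}
Finally, choose $b$ so large that $\zeta_0b/4\ge K_*+2$ and $(b-\sigma)\sum_j|y_j|\ge\|y\|$ for all $y$.

\emph{The function.} Let $k_j(s)=\min\{\omega_j^2+(1-\delta)s^2,\,h\}$, and let $\phi_j$ solve $\phi_j'=k_j(\phi_j)$ with $\phi_j(0)=0$. Define $F_j$ by $F_j(0)=0$ and $F_j'=\max(-b,\min(\phi_j,b))$. Set
\[
F(y)=-\theta\cdot y+\sum_jF_j(y_j),\qquad\zeta=\zeta(y)=\sum_jF_j'(y_j)u_j.
\]
Then $-\nabla F=\theta-\zeta$ and $|\zeta|^2=\sum_jF_j'(y_j)^2$. Also $0\le F_j''\le k_j(\phi_j)\le h$ almost everywhere, so $\nabla F$ is $C_3h$-Lipschitz.

\emph{The growth rate.} Let $w=e^{-F}$ for the moment. If $|\zeta|\ge\zeta_0$, then \eqref{eq:LwPsi} and \eqref{eq:far} give $\cL_vw/w\ge\Psi(\theta)+\zeta_0|\zeta|/4$. This is at least $K_*+2$ outside the box
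\[
Q=\{y:|y_j|\le L_j\text{ for all }j\},\qquad L_j=\phi_j^{-1}(b).
\]

Now suppose that $|\zeta|<\zeta_0$, so that $F_j'(y_j)=\phi_j(y_j)$ for all $j$. The function $\log k_j(\phi_j(\cdot))$ has derivative $k_j'(\phi_j)$, which is bounded by $2\sqrt h\le2\zeta_0$. Therefore
\[
F(y+z)-F(y)-z\cdot\nabla F(y)\le\tfrac12\sum_jk_j(\phi_j(y_j))\,z_j^2e^{2\zeta_0|z_j|}.
\]
Insert this in \eqref{eq:Lw}, and use $e^{-s}\ge1-s$ and \eqref{eq:local}. Since $(1+\frac\delta2)(1-\delta)\le1-\frac\delta2$, we get
\begin{align*}
\frac{\cL_vw}w&\ge\Psi(\theta)+\frac12\sum_j\Big[(1-\tfrac\delta2)\phi_j(y_j)^2-(1+\tfrac\delta2)\big(\omega_j^2+(1-\delta)\phi_j(y_j)^2\big)\Big]\\
&\ge\Psi(\theta)-\frac{1+\delta}2\sum_j\omega_j^2.
\end{align*}
Together with \eqref{eq:omega}, the two cases show that, everywhere,
\begin{equation}\label{eq:growth}
\frac{\cL_vw}{w}\ge1-I(v)-\frac{\pi^2\sigma^2+\ep/2}{2\ell^2}.
\end{equation}

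\emph{The size of $w$ on $Q$.} We have
\[
L_j=\int_0^b\frac{ds}{k_j(s)}\le\frac\pi{2\omega_j\sqrt{1-\delta}}+\frac bh,\qquad F_j(L_j)=\int_0^b\frac{s\,ds}{k_j(s)}\le C\log\ell.
\]
In particular, $L_j\le C\ell$ and $2\sigma L_1\le(1-\delta)\ell+C$. Since $F_j(s)\ge b(|s|-L_j)_+$, we have $F\ge-\sigma L_1$ and $F(y)\ge\|y\|-C\ell$ everywhere. On $Q$ we have $F\le\sigma L_1+C\log\ell$. As $F(0)=0$, the function $F$ attains its minimum at some $y^*$ with $\|y^*\|\le C\ell$.

Replace $w$ by $w(y)=\exp(F(y^*)-F(y^*+y))$. The bounds on $\cL_vw/w$ are simply translated, and (W1) holds for a suitable constant $B$. Moreover,
\[
w\ge\ell^{-C}N^{-1+\delta}\qquad\text{on }Q-y^*.
\]
Take $A=N^{\delta/3}$, $\eta=\ell^{-3}$ and $R=c\ell$ with $c=\delta/(3B)$. Then $2Ae^{BR}/(\eta N)=2\ell^3N^{-1+2\delta/3}$, which is smaller than $w$ on $Q-y^*$ for large $N$. If \eqref{eq:room} holds with this $c$ and with $C=K_*$, then \eqref{eq:growth} gives
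\[
\cL_vw/w\ge K_*\varrho(R)+\ep/(4\ell^2)\ge K_*\varrho(R)+3\eta.
\]
So the second case of (W2) holds on $Q-y^*$, and the first holds outside it.\qed

\end{document}
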